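\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{notation}{Notation}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\cell}{\mathsf C}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Sharp bounds for transverse increments]{Sharp Fluctuation Bounds for Transverse Increments in First Passage Percolation}
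\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study first passage percolation on $\ZZ^d$, $d\ge2$, with i.i.d.\ continuous edge-weights having an exponential moment. Suppose that passage times over distance $r$ have standard deviation of order $\sigma(r)$, that they are exponentially concentrated on this scale, and that $\sigma$ grows roughly like a power. We determine, up to constant factors, the variance of the difference between the passage times to two transversally separated points. The result holds in every direction and assumes nothing about the limit shape. Earlier bounds required curvature and lost unbounded factors. A main step is to show that the assumptions on passage times force the limit shape to be differentiable and strictly convex, with power-type bounds. We also prove that the nonrandom fluctuations are $O(\sigma(r))$ whenever exponential concentration holds on a power-like scale $\sigma(r)$. In particular they are $O(\sqrt{r/\log r})$ with no unproved assumption.
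\end{abstract}

\subjclass[2020]{Primary 60K35; Secondary 82B43}
\keywords{first passage percolation, increments, limit shape, nonrandom fluctuations}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the change in a first passage time when one endpoint is moved parallel to the boundary of the limit shape.

\subsection{The model}

Fix $d\ge2$. The nearest-neighbor edges of $\ZZ^d$ carry i.i.d.\ nonnegative weights. We always assume that their distribution is continuous and has a finite exponential moment. Paths are self-avoiding lattice paths, and $T(\gamma)$ is the total weight of the path $\gamma$. For $x,y\in\ZZ^d$, the passage time $T(x,y)$ is the least weight of a path from $x$ to $y$. The almost surely unique minimizer is the geodesic $\Gamma(x,y)$. For $x,y\in\RR^d$ these symbols refer to the lattice points $\lfloor x\rfloor,\lfloor y\rfloor$. Put
\[
h(x):=\E T(0,x),\qquad g(x):=\lim_{n\to\infty}h(nx)/n .
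\]
Then $g$ is a norm, and its unit ball $\mathcal B$ is the limit shape. The shape theorem says that $T(0,x)=g(x)+o(|x|)$ almost surely, where $|\cdot|$ is the Euclidean norm; see \cite{ADH}. On $\ZZ^d$ the function $h$ is subadditive and $h\ge g$. On $\RR^d$ we have $h\ge g-C$ and $|\E T(x,y)-h(y-x)|\le C$.

\begin{notation}
A linear functional $p$ \emph{supports $g$ at} $x\neq0$ if $p\le g$ and $p(x)=g(x)$. Let $\PP$ be the set of all supporting functionals, and for $p\in\PP$ put
\[
G_p:=g-p.
\]
This function is nonnegative, subadditive and positively homogeneous. A \emph{direction} is a pair $(\theta,p)$ in which $\theta$ is a unit vector and $p$ supports $g$ at $\theta$. A vector $v$ is \emph{tangent} if $p(v)=0$. The corresponding \emph{transverse increment} is $T(0,n\theta+v)-T(0,n\theta)$.
\end{notation}

\subsection{Heuristics and earlier work}

Suppose passage times over distance $r$ fluctuate on the scale $\sigma(r)$. One can reach $n\theta+v$ by following $\Gamma(0,n\theta)$ and leaving it at distance $r$ from its end. The deterministic cost of doing so is about $g(r\theta+v)-g(r\theta)$, and the random error is about $\sigma(r)$. The increment should therefore have size $\sigma(k)$, where $k$ is the value of $r$ that balances the two. If $\partial\mathcal B$ has quadratic curvature, then $k\asymp\Delta^{-1}(|v|)$, where
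\[
\Delta(r):=(r\sigma(r))^{1/2}.
\]

Gangopadhyay \cite{Gan} confirmed this prediction up to unbounded factors. He works in $d=2$, under the assumptions of the next subsection, and assumes two-sided quadratic curvature uniformly over a sector. Write $L=|v|$ and $\Sigma=\sigma(\Delta^{-1}(L))$. His upper bound is on the scale $\Sigma(\log L)^\eta$, for any $\eta>0$. His lower bound for the variance is $\Sigma^2\exp(-(\log L)^\nu)$, for any $\nu>1/2$. Alexander \cite{AleGeo} has an upper bound with a logarithmic loss in general dimension, also under curvature.

One source of these losses is the nonrandom fluctuation $h-g$. The method of \cite{Ale97} bounds it by $\sigma(r)\log r$, and \cite{Gan} improves this to $\sigma(r)(\log r)^\eta$ in curved sectors. The best unconditional lattice bound that we know of is $\sqrt{r\log r}$ \cite{Tes,DK}. For rotationally invariant models, bounds without logarithms are due to Alexander \cite{AleUni} and to Basu, Sidoravicius and Sly \cite{BSS23}. Armstrong and Bou-Rabee \cite{AB} prove concentration on a scale $r^{1/2-\eps}$ for such models, and report a lattice variance bound under a nondegenerate $C^{2,\alpha}$ condition on $g$.

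Curvature of $\mathcal B$ is not known for any weight distribution. Lalley \cite{Lal} derived strict convexity from hypotheses on straightness of geodesics and on limit laws. The recent preprint \cite{OAI} proves strict convexity and differentiability for exponential weights on $\ZZ^2$.

\subsection{Assumptions}

The following conditions on a function $\sigma:(0,\infty)\to(0,\infty)$ are those of \cite{Gan}, except that we need only one half of the third.

\begin{assumption}
There are $C,c>0$ such that, for $|y-x|\ge C$ and $t>0$,
\begin{equation}\tag{A1}\label{A1}
\Prob\big(|T(x,y)-h(y-x)|\ge t\sigma(|y-x|)\big)\le Ce^{-ct}.
\end{equation}
\end{assumption}

\begin{assumption}
There are $C,c>0$ and $0<\alpha\le\beta<1$ such that, for $R>r>0$,
\begin{equation}\tag{A2}\label{A2}
c(R/r)^\alpha\le\sigma(R)/\sigma(r)\le C(R/r)^\beta .
\end{equation}
\end{assumption}

\begin{assumption}
There are $C,\eps_0>0$ such that, for $|y-x|\ge C$,
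\begin{equation}\tag{A3}\label{A3}
\Prob\big(T(x,y)\ge h(y-x)+\eps_0\sigma(|y-x|)\big)\ge\eps_0 .
\end{equation}
\end{assumption}

We take $\sigma$ continuous and strictly increasing. This loses nothing, since $\int_0^r s^{-1}\sup_{t\le s}\sigma(t)\,ds$ is comparable to $\sigma(r)$.

The three assumptions together are not known for any weight distribution. The first two, however, always hold with $\sigma(r)=(r/\log(r+2))^{1/2}$. For this $\sigma$, \eqref{A1} is the concentration theorem of Damron, Hanson and Sosoe \cite{DHS}.

\begin{definition}
A direction $(\theta,p)$ is \emph{curved} if $G_p(\theta+v)\asymp|v|^2$ for tangent $v$ with $|v|\le1$. It is \emph{regular}, with constant $K\ge1$, if for all $x\ne0$, all $q$ supporting $g$ at $x$, and all $y\in\RR^d$,
\begin{equation}\tag{R}\label{R}
G_p(y)\le K\Big(G_q(y)+\frac{|y|}{|x|}G_p(x)\Big),\qquad
G_q(y)\le K\Big(G_p(y)+\frac{|y|}{|x|}G_p(x)\Big).
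\end{equation}
\end{definition}

The directions treated in \cite{Gan} are curved, and curved directions are regular (Lemma~\ref{lem:curved}).

\subsection{Main results}

\begin{notation}
Fix a direction. For tangent $v$, the quantity $g(r\theta+v)-g(r\theta)=G_p(r\theta+v)$ is nonincreasing in $r$, because $G_p(\theta)=0$. Define
\begin{align*}
k_\theta(v)&:=\min\{r\ge1:\ g(r\theta+v)-g(r\theta)\le\sigma(r)\},\\
\mathcal I(k)&:=\{v:\ p(v)=0,\ k_\theta(v)\le k\}.
\end{align*}
We write $\osc$ for supremum minus infimum. Let $\mathcal D(n,L)$ be the oscillation of $T(0,n\theta+v)$ over tangent $v$ with $|v|\le L$.
\end{notation}

Our main result has no hypothesis on the limit shape.

\begin{theorem}\label{thm:main}
Assume \eqref{A1}--\eqref{A3}. There are $c,C,L_0>0$ such that the following holds in every direction. Let $v$ be tangent with $L_0\le|v|\le n$, and put
\begin{gather*}
k:=\min\{k_\theta(v),n\},\\
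D:=T(0,n\theta+v)-T(0,n\theta),\qquad \bar D:=g(n\theta+v)-g(n\theta).
\end{gather*}
Then
\[
c\,\sigma(k)^2\le\Var D\le C\sigma(k)^2,
\]
and $\Prob(|D-\bar D|\ge t\sigma(k))\le2e^{-ct}$ for all $t>0$.
\end{theorem}

The upper bound holds simultaneously for all $v\in\mathcal I(k)$. In regular directions it does not need \eqref{A3}.

\begin{theorem}\label{thm:upper}
Assume \eqref{A1} and \eqref{A2}, and let $(\theta,p)$ be regular with constant $K$. There is $c=c(K)>0$ such that, for $1\le k\le n$ and $t>0$,
\[
\Prob\Big(\osc_{v\in\mathcal I(k)}T(0,n\theta+v)\ge t\sigma(k)\Big)\le2e^{-ct}.
\]
\end{theorem}

In particular, both correction factors of \cite{Gan} can be removed.

\begin{corollary}\label{cor:curved}
Assume \eqref{A1} and \eqref{A2}, and let $(\theta,p)$ be curved. There are $c,L_0>0$ such that, for $L_0\le L\le\Delta(n)$ and $t>0$,
\[
\Prob\big(\mathcal D(n,L)\ge t\sigma(\Delta^{-1}(L))\big)\le2e^{-ct}.
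\]
If \eqref{A3} also holds, then $\Var D\asymp\sigma^2(\Delta^{-1}(L))$ for tangent $v$ with $|v|=L$.
\end{corollary}

\begin{proof}
For tangent $v$ and $r\ge|v|$ we have $G_p(r\theta+v)\asymp|v|^2/r$. Hence $k_\theta(v)\asymp\Delta^{-1}(|v|)$ for large $|v|$, and Theorem~\ref{thm:main} gives the variance. With $k=\Delta^{-1}(L)$ we also have $G_p(k\theta+v)\le C\sigma(k)$ for $|v|\le L$. The tail bound follows from Theorem~\ref{thm:upper} with $C\sigma$ in place of $\sigma$.
\end{proof}

The next theorem is the reason that no curvature hypothesis is needed in Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:shape}
Assume \eqref{A1}--\eqref{A3}. Then all directions are regular, with a common constant $K$. The norm $g$ is $C^1$ away from $0$, and $\mathcal B$ is strictly convex. More precisely, there are $1<\gamma_1\le\gamma_2$ such that, for all unit vectors $\theta,x$,
\[
c|x-\theta|^{\gamma_2}\le g(x)-\nabla g(\theta)\cdot x\le C|x-\theta|^{\gamma_1}.
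\]
\end{theorem}

All of these results use the following bound.

\begin{theorem}\label{thm:nrf}
Under \eqref{A1} and \eqref{A2}, $h(x)\le g(x)+C\sigma(|x|)$ for all $|x|\ge1$.
\end{theorem}

Together with \cite{DHS}, our estimates give two statements that need no unproved assumption.

\begin{theorem}\label{thm:uncond}
For every continuous weight distribution with an exponential moment:
\begin{enumerate}
\item[(i)] $h(x)\le g(x)+C(|x|/\log|x|)^{1/2}$ for $|x|\ge2$;
\item[(ii)] for almost every $\theta$ there is $C_\theta$ such that, for $L\ge2$ and $N\ge C_\theta L^2$,
\[
\frac1N\int_N^{2N}\E\,\mathcal D(n,L)\,dn\le C_\theta\frac{L^{2/3}}{(\log L)^{1/3}}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
In the plane one expects $\Var D\asymp L$. Under the hypotheses of Corollary~\ref{cor:curved}, including \eqref{A3}, this is now equivalent to $\sigma(r)\asymp r^{1/3}$ for large $r$. We do not prove either statement, nor that one may take $\gamma_1=\gamma_2=2$. We also do not revisit the long-range correlations studied in \cite{Gan}.
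\end{remark}

\begin{remark}
Several of our tools have precedents. Dyadic chaining of passage times appears in \cite{BSS14}, and a version close to ours appears in \cite{AB}. We run it on sublevel sets of $G_p$, whose convexity replaces curvature. The convex hull argument of Section~\ref{sec:nrf} is Alexander's \cite{Ale97}. Following a geodesic through successive scales, as in Section~\ref{sec:upper}, goes back to \cite{New,BSaS}. Barriers built from positive correlation are used in \cite{BSS14}, and \cite{BSS23} has a lower tail bound for rotationally invariant planar models that is related to Proposition~\ref{prop:fast}. Amplifying a fast crossing by independent translates, as in Section~\ref{sec:shape}, is also a step in \cite{OAI}. Inequality \eqref{eq:quasi} is a form of the engulfing property from Monge--Amp\`ere theory \cite{GH}.
\end{remark}

\begin{remark}
Constants $c,C$ may change from line to line. They depend on $d$, $\sigma$, the weight distribution and any indicated parameters. Unless stated otherwise, they are uniform over $p\in\PP$.
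\end{remark}

\section{Passage times between cells}

From now on \eqref{A1} and \eqref{A2} are in force.

\begin{notation}
For a random variable $X$, let $\|X\|:=\inf\{s>0:\E e^{|X|/s}\le2\}$. This is a norm, and $\Prob(|X|>t\|X\|)\le2e^{-t}$.
\end{notation}

We use two consequences of the union bound. First, the maximum of $m$ variables of norm at most $1$ has norm at most $C\log(m+1)$. Second, if $\|V_i\|\le B$, and the numbers $w_i\ge0$ satisfy $\#\{i:w_i\le t\}\le B(1+t)^{2d}$ for all $t\geq0$, then
\begin{equation}\label{eq:weighted}
\big\|\sup\nolimits_i(V_i-w_i)_+\big\|\le C(B).
\end{equation}
Assumption \eqref{A1} gives
\begin{equation}\label{eq:conc}
\|T(x,y)-h(y-x)\|\le C\sigma(r)\qquad(|y-x|\le r,\ r\ge1).
\end{equation}

\begin{notation}
For $p\in\PP$, the \emph{reduced times} are $T_p(x,y):=T(x,y)-p(y-x)$ and, for a path $\gamma$ from $x$ to $y$, $T_p(\gamma):=T(\gamma)-p(y-x)$. They obey the triangle inequality and add along paths, but they can be negative. For $r\ge1$ put
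\[
S_r:=\{y:\ |y|\le r,\ G_p(y)\le\sigma(r)\},\qquad Q_r:=S_r-S_r .
\]
The set $S_r$ is a convex body containing $0$. Let $N_r$ be the norm with unit ball $Q_r$. We add a superscript $p$ when several functionals are in use, and otherwise write $G=G_p$.
\end{notation}

Homogeneity gives
\begin{equation}\label{eq:N}
\frac{|y|}{2r}\le N_r(y)\le\frac{|y|}r+\frac{G(y)}{\sigma(r)}\le\frac{C|y|}{\sigma(r)}.
\end{equation}
For $1\le r\le R$, \eqref{A2} gives
\begin{equation}\label{eq:Q}
Q_r\subset Q_R,\qquad Q_r\subset C(r/R)^\alpha Q_R,\qquad Q_R\subset C(R/r)Q_r .
\end{equation}

A convex body $S$ with centroid $\mathbf m$ satisfies Minkowski's inclusion $-(S-\mathbf m)\subset d(S-\mathbf m)$. So, with $\kappa:=1/(3d+3)$,
\begin{equation}\label{eq:centroid}
\mathbf m+3\kappa(S-S)\subset S .
\end{equation}
Given a convex body $S\subset S_r$, a number $\eps\in(0,1]$ and a point $a\in\RR^d$, define the \emph{$\eps$-cell} $\cell(a):=a+\kappa\eps(S-S)$ and the points $a^\pm:=a\pm\eps\mathbf m$. By \eqref{eq:centroid}, both $x-a^-$ and $a^+-x$ lie in $\eps S$ when $x\in\cell(a)$. Put
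\[
U(a):=\sup_{x\in\cell(a)}\max\{0,\,T_p(a^-,x),\,T_p(x,a^+)\}.
\]
Let $\Lambda(r)$ be the least $\Lambda\ge2$ such that $h(x)-g(x)\le\Lambda\sigma(|x|\vee1)$ for all $|x|\le r$. It is finite.

\begin{lemma}\label{lem:chain}
We have $\|U(a)\|\le C\big(1+\Lambda(r)\eps^\alpha\sigma(r)\big)$.
\end{lemma}

\begin{proof}
Put $\eps_i=2^{-i}\eps$, and let $J\ge0$ be least with $\eps_Jr\le1$. Cover $\cell(a)$ by at most $C2^{di}$ translates of $\kappa\eps_i(S-S)$, using $\cell(a)$ itself when $i=0$. For $x\in\cell(a)$, let $\pi_i(x)$ be the center of a translate containing $x$, and put $x_i=\pi_i(x)+\eps_i\mathbf m$. Then $x_0=a^+$. By \eqref{eq:centroid}, $x_i-x_{i+1}\in\eps_{i+1}S$ and $x_J-x\in\eps_JS$.

For $i<J$ it follows that
\[
T_p(x_{i+1},x_i)\le\eps_i\sigma(r)+\Lambda(r)\sigma(\eps_ir)+|T(x_{i+1},x_i)-h(x_i-x_{i+1})|.
\]
There are at most $C4^{di}$ possible pairs $(x_{i+1},x_i)$. By \eqref{eq:conc} and \eqref{A2}, the supremum over $x$ of the right side has norm at most $C(\Lambda(r)+i)\eps_i^\alpha\sigma(r)$. These bounds sum to at most $C\Lambda(r)\eps^\alpha\sigma(r)$.

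Since $|x_J-x|\le1$, the last link $T_p(x,x_J)$ is at most $C$ plus the weights of boundedly many edges near $x_J$. The supremum of this bound has norm at most $C(J+1)\le C(1+\eps^\alpha\sigma(r))$. The triangle inequality now bounds $T_p(x,a^+)$. For $T_p(a^-,x)$, use the points $\pi_i(x)-\eps_i\mathbf m$.
\end{proof}

Except in the proof of Theorem~\ref{thm:uncond}, we take $S=S_r$. An \emph{$\eps$-net at scale $r$} is a maximal set of points with pairwise $N_r$-distances greater than $\kappa\eps$. Its cells cover $\RR^d$, and an $N_r$-ball of radius $t$ contains at most $C((1+t)/\eps)^d$ of its points. For $x\in\cell(a)$ and $y\in\cell(b)$ we have
\begin{gather}
T_p(a^-,b^+)-U(a)-U(b)\le T_p(x,y)\le T_p(a^+,b^-)+U(a)+U(b),\label{eq:sandwich}\\
(b^+-a^-)-(y-x)\in2\eps S_r,\qquad (y-x)-(b^--a^+)\in2\eps S_r.\label{eq:shift}
\end{gather}

An \emph{$r$-step} is a path whose last vertex is its only vertex at distance at least $r$ from the first. Every path splits into consecutive $r$-steps and a remainder of displacement less than $r$. For net points $a,b$, let $Y_{ab}$ be the least reduced time of an $r$-step from $\cell(a)$ to $\cell(b)$, or $+\infty$ if there is none.

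\begin{lemma}\label{lem:BK}
Let $\phi(t)=t$ or $\phi(t)=t_+$, let $s>0$, and put
\[
Z:=\sup_a\sum_b\E e^{-\phi(Y_{ab})/s}.
\]
The probability that some path from $0$ consists of $r$-steps $\gamma_1,\dots,\gamma_m$ with $\sum_i\phi(T_p(\gamma_i))\le ms$ is at most $(12Z)^m$.
\end{lemma}

\begin{proof}
Fix $a_0$ with $0\in\cell(a_0)$. Given such a path, choose $a_i$ so that $\gamma_i$ ends in $\cell(a_i)$, and put $j_i=\lfloor\phi(T_p(\gamma_i))/s\rfloor$. Then $\sum j_i\le m$, and the events $\{\phi(Y_{a_{i-1}a_i})<(j_i+1)s\}$ are witnessed by disjoint sets of edges. By the van den Berg--Kesten inequality (\cite{BK}; see \cite{AGH} for general product measures), such a disjoint occurrence has probability at most the product of the probabilities. The probability in the lemma is therefore at most
\[
\sum_{(a_i),(j_i)}\ \prod_{i=1}^m e^{1-j_i}\,\Prob\big(\phi(Y_{a_{i-1}a_i})<(j_i+1)s\big).
\]
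To finish, use $\sum_{j>y-1}e^{1-j}\le12e^{-y}$.
\end{proof}

\section{Upper bound on nonrandom fluctuations}\label{sec:nrf}

We prove Theorem~\ref{thm:nrf} by showing that $\Lambda\le C\log\Lambda$.

\begin{lemma}\label{lem:good}
There is $r_0$ such that, for every $r\ge r_0$ and $p\in\PP$, some $y\in\ZZ^d$ with $r/2\le|y|\le2r$ satisfies $h(y)-p(y)\le C\sigma(r)\log\Lambda(r)$.
\end{lemma}

\begin{proof}
Take an $\eps$-net at scale $r$ with $\eps=\Lambda(r)^{-1/\alpha}/20$. Then $\|U(a)\|\le C\sigma(r)$ by Lemma~\ref{lem:chain}. Let $\eta$ be the infimum of $h(z)-p(z)$ over $z\in\RR^d$ with $0.9r\le|z|\le1.2r$.

If an $r$-step joins $\cell(a)$ to $\cell(b)$, then $z=b^+-a^-$ is in this range by \eqref{eq:shift}. By \eqref{eq:sandwich} and \eqref{eq:conc},
\[
Y_{ab}\ge h(z)-p(z)-V_{ab},\qquad\|V_{ab}\|\le s:=C_1\sigma(r).
\]
Also $h(z)-p(z)\ge\frac12\eta+\frac12G(z)-C$, and $G(z)\ge\sigma(r)(N_r(b-a)-3)$ by \eqref{eq:N}. So, for $\phi(t)=t$,
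\[
Z\le Ce^{-\eta/(2s)}\sup_a\sum_be^{-N_r(b-a)/(2C_1)}\le C\eps^{-d}e^{-\eta/(2s)}.
\]

Now let $p$ support $g$ at the unit vector $\theta$, and split $\Gamma(0,n\theta)$ into $r$-steps. There are at least $n/(r+1)-C$ of them. Their total reduced time is at most $T_p(0,n\theta)+Cr$, which is $o(n)$ almost surely. Hence the event of Lemma~\ref{lem:BK} almost surely occurs for infinitely many $m$. The Borel--Cantelli lemma forces $12Z\ge1$. Thus $\eta\le C\sigma(r)\log\Lambda(r)$, and it remains to round a near-minimizer to the lattice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nrf}]
Let $R\ge\sqrt d$ and $\Lambda=\Lambda(R)$, and let $M\ge4(d+1)$ be a constant to be chosen. Take $x\in\ZZ^d$ with $Mr_0\le|x|\le2R$, and put $r=|x|/M$. Let $\mathcal H$ be the convex hull of the points $y/h(y)$ with $y\in\ZZ^d$ and $r/2\le|y|\le2r$. By Lemma~\ref{lem:good},
\[
\max_{\mathcal H}p\ge1-\rho\quad\text{for every }p\in\PP,\qquad\text{where }\rho:=C\sigma(r)(\log\Lambda)/r.
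\]

Suppose $\rho\le1/2$. Since $\PP$ consists of all functionals with $\max_{\mathcal B}p=1$, we get $(1-\rho)\mathcal B\subset\mathcal H$. By Carath\'eodory's theorem, $x=\sum_{i=1}^{d+1}b_iy_i$ with $y_i$ as above, $b_i\ge0$, and $\sum b_ih(y_i)=g(x)/(1-\rho)$. The lattice point $z=\sum(b_i-\lfloor b_i\rfloor)y_i$ has $|z|\le2(d+1)r\le R$, so
\[
h(z)\le g(z)+C\Lambda\sigma(r)\le\sum(b_i-\lfloor b_i\rfloor)h(y_i)+C\Lambda\sigma(r).
\]
Subadditivity gives $h(x)\le\sum\lfloor b_i\rfloor h(y_i)+h(z)$. Hence
\[
h(x)-g(x)\le C\rho|x|+C\Lambda\sigma(r)\le\big(CM\log\Lambda+C_2M^{-\alpha}\Lambda\big)\sigma(|x|).
\]
If $\rho>1/2$, the same bound follows from $h(x)\le C|x|$.

Fix $M$ with $C_2M^{-\alpha}\le1/4$. Allowing for rounding and for points of bounded norm, we obtain $\Lambda\le C\log\Lambda+\Lambda/2$. So $\Lambda(R)$ is bounded.
\end{proof}

For the rest of the paper we may therefore use
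\begin{equation}\label{eq:sharp}
\begin{gathered}
\|T_p(x,y)-G(y-x)\|\le C\sigma(r)\quad(|y-x|\le r,\ r\ge1),\\
\|U(a)\|\le C(1+\eps^\alpha\sigma(r)).
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:uncond}]
Take $\sigma(r)=(r/\log(r+2))^{1/2}$. Part (i) is then Theorem~\ref{thm:nrf}.

By Alexandrov's theorem, for almost every $\theta$ we have $G(\theta+v)\le C_\theta|v|^2$ for all tangent $v$. For small $c_\theta$, the cylinder
\[
S=\{t\theta+v:\ r/4\le t\le r/2,\ p(v)=0,\ |v|\le c_\theta\Delta(r)\}
\]
then lies in $S_r$. Its centroid is $t_0\theta$, where $t_0=3r/8$. Choose $r$ with $\kappa c_\theta\Delta(r)=L$, and form the cell of $a=n\theta$ with this $S$ and $\eps=1$. It contains $a+v$ for all tangent $v$ with $|v|\le L$. Every $x$ in the cell satisfies
\[
T_p(0,a^+)-U(a)\le T_p(0,x)\le T_p(0,a^-)+U(a).
\]
With $\varphi(s)=h(s\theta)-g(s\theta)$ and $n\ge r$, this yields
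\[
\E\,\mathcal D(n,L)\le C\sigma(r)+\varphi(n-t_0)-\varphi(n+t_0).
\]
For $N\ge r$ we have $|\varphi|\le C\sigma(N)$ on $[0,3N]$. The integral over $[N,2N]$ telescopes, so the average is at most $C\sigma(r)+Cr\sigma(N)/N\le C\sigma(r)$. Finally, $r\le C_\theta L^2$ and $\sigma(r)\le C_\theta L^{2/3}(\log L)^{-1/3}$.
\end{proof}

\section{Upper bound on transverse increments}\label{sec:upper}

\begin{lemma}\label{lem:curved}
A curved direction is regular.
\end{lemma}

\begin{proof}
Constants here depend on the direction. Curvature and convexity give $G(x)\asymp|x-\theta|^2$ for unit $x$, and $G(z)\le C|z-\theta|^2$ for all $z$. Let $q$ support $g$ at a unit vector $x$, and put $s=|x-\theta|$. Then $\psi=q-p$ is a subgradient of $G$ at $x$, so $|\psi|\le Cs$. Also $\psi(x)=G(x)$. For unit $y$ we get
\[
|\psi(y)|\le Cs^2+Cs|y-\theta|\le\tfrac12G(y)+CG(x).
\]
Since $G_q=G-\psi$, \eqref{R} follows by homogeneity.
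\end{proof}

In the rest of this section $(\theta,p)$ is regular, and constants may depend on $K$. If $q$ supports $g$ at $x$, then $q-p=G-G_q$ is a subgradient of $G$ at $x$. The two halves of \eqref{R} therefore give, for $x\neq0$ and all $y$,
\begin{align}
G(x-y)+G(y)&\ge\Big(1-\frac{|y|}{|x|}\Big)G(x)+\frac1KG(y),\label{eq:Ra}\\
G(x+y)&\ge\Big(1-K\frac{|y|}{|x|}\Big)G(x)-KG(y).\label{eq:Rb}
\end{align}

\begin{lemma}\label{lem:unif}
Let $\delta\in(0,1)$, $r\ge1$ and $z\in\RR^d$. There is $X\ge0$ with $\|X\|\le C(\delta)$ such that, whenever $\delta r\le|y-x|\le r/\delta$,
\[
|T_p(x,y)-G(y-x)|\le\delta G(y-x)+\sigma(r)\big(\delta N_r(y-z)+X\big).
\]
\end{lemma}

\begin{proof}
Use an $\eps$-net with $\eps=\delta^2/(20K)$. Let $x\in\cell(a)$, $y\in\cell(b)$ and $w=y-x$. A vector $\zeta\in2\eps S_r$ has $|\zeta|\le\delta|w|/(10K)$ and $G(\zeta)\le\sigma(r)$. Applying \eqref{eq:Rb} at $w$ and at $w-\zeta$ gives
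\[
G(w+\zeta)\ge(1-\tfrac\delta2)G(w)-K\sigma(r),\qquad G(w-\zeta)\le(1+\tfrac\delta2)G(w)+2K\sigma(r).
\]
By \eqref{eq:sandwich}, \eqref{eq:shift} and \eqref{eq:sharp},
\[
|T_p(x,y)-G(w)|\le\tfrac\delta2G(w)+\sigma(r)V_{ab},
\]
where $V_{ab}$ does not depend on $x,y$ and $\|V_{ab}\|\le C(\delta)$. By \eqref{eq:weighted}, all relevant pairs satisfy $V_{ab}\le X'+\frac\delta2N_r(b-a)+\delta N_r(b-z)$, with $\|X'\|\le C(\delta)$. Finally, $N_r(b-z)\le N_r(y-z)+1$, and \eqref{eq:N} gives $N_r(b-a)\le1+1/\delta+G(w)/\sigma(r)$.
\end{proof}

\begin{proposition}\label{prop:osc}
There is $c_0>0$ such that, for $1\le k\le c_0n$,
\[
\Big\|\osc_{z\in n\theta+Q_k}T_p(0,z)\Big\|\le C\sigma(k).
\]
\end{proposition}

\begin{proof}
Let $M\ge16K+d$ be a constant to be chosen, and put $\delta=c_0=1/(2M)$. Put $r_j=M^jk$ and $s_j=\sigma(r_j)$, and let $J\ge1$ be largest with $r_J\le n/2$. Let $X_j$ be given by Lemma~\ref{lem:unif} at scale $r_j$ and at the point $a=n\theta$.

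Take $z\in a+Q_k$, so that $|z-a|\le2k\le n/M$. For $1\le j\le J$, let $v_j$ be the last vertex of $\Gamma(0,z)$ at distance at least $r_j$ from $z$. Let $v_{J+1}=0$. Put
\[
x_j=z-v_j,\qquad E_j=G(x_j),\qquad\rho_j=|x_j|/|x_{j+1}|.
\]
For $j\le J$ we have $r_j\le|x_j|\le r_j+1$, and the lengths of $x_j$, $x_{j+1}$ and $x_{j+1}-x_j$ lie in $[\delta r_{j+1},r_{j+1}/\delta]$. Also $\rho_j\le2/M$ for $j<J$, and $\rho_J\le1$.

Apply Lemma~\ref{lem:unif} at scale $r_{j+1}$ to the three terms of
\[
T_p(v_{j+1},v_j)+T_p(v_j,z)=T_p(v_{j+1},z).
\]
Since $N_{r_{j+1}}(z-a)\le1$ and $N_{r_{j+1}}(v_j-a)\le2+E_j/s_{j+1}$, we get
\[
(1-\delta)\big(G(x_{j+1}-x_j)+E_j\big)\le(1+\delta)E_{j+1}+\delta E_j+(1+3X_{j+1})s_{j+1}.
\]
By \eqref{eq:Ra}, $G(x_{j+1}-x_j)+E_j\ge(1-\rho_j)E_{j+1}+E_j/K$. As $\delta\le1/(4K)$, it follows that
\begin{equation}\label{eq:rec}
E_j\le2K(M^{-1}+\rho_j)E_{j+1}+2K(1+3X_{j+1})s_{j+1}.
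\end{equation}
We have $s_{j+1}/s_j\le CM^\beta$ with $\beta<1$. So we can fix $M$ such that, for $j<J$,
\[
E_j/s_j\le\tfrac12E_{j+1}/s_{j+1}+C(1+X_{j+1}).
\]

To start this recursion, write $z+y'=a+y$ with $y,y'\in S_k$. Then \eqref{eq:Rb} gives $E_{J+1}=G(z)\le C\sigma(k)$. By \eqref{eq:rec}, $E_J\le C(1+X_{J+1})s_J$. Iterating,
\[
E_1\le C\sigma(k)\,\Xi,\qquad\Xi:=1+\sum_{j\le J+1}2^{-j}X_j .
\]
The variable $\Xi$ does not depend on $z$, and $\|\Xi\|\le C$.

Let $z'$ be another point of $a+Q_k$. Then $(z'-v_1)+y'=x_1+y$ for some $y,y'\in2S_k$, and $|z'-v_1|\ge r_1/2$. So \eqref{eq:Rb} gives $G(z'-v_1)\le2E_1+C\sigma(k)$. Since $v_1$ lies on $\Gamma(0,z)$, Lemma~\ref{lem:unif} at scale $r_1$ yields
\[
T_p(0,z')-T_p(0,z)\le T_p(v_1,z')-T_p(v_1,z)\le C\sigma(k)\,\Xi.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For $v\in\mathcal I(k)$ we have $g(v)\le2g(k\theta)+\sigma(k)$, so
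\begin{equation}\label{eq:vk}
|v|\le Ck .
\end{equation}
Hence $N_k(v)\le N_k(k\theta+v)+N_k(k\theta)\le C$, and \eqref{eq:Q} gives $\mathcal I(k)\subset Q_{C_1k}$ for some $C_1\ge1$. On $n\theta+\mathcal I(k)$ the functions $T(0,\cdot)$ and $T_p(0,\cdot)$ differ by a constant. So Proposition~\ref{prop:osc} proves the theorem when $C_1k\le c_0n$.

Otherwise $\sigma(n)\le C\sigma(k)$. Every $z\in n\theta+\mathcal I(k)$ has $|z|\asymp n$, $G(z)\le\sigma(k)$ and $N_n(z-n\theta)\le C$. Lemma~\ref{lem:unif} at scale $n$ then gives $\|\sup_z|T_p(0,z)|\|\le C\sigma(k)$.
\end{proof}

\section{Slow and fast paths}

From here on we also assume \eqref{A3}. In this section $p\in\PP$ is arbitrary, and no regularity is assumed. The goal is to find paths that beat $p$ by a multiple of $\sigma$.

\begin{proposition}\label{prop:fast}
There are $A_*,\delta_*,R_0>0$ with the following property. For all $p\in\PP$ and $R\ge R_0$, with probability at least $\delta_*$ the set $A_*Q_R$ contains a path $\gamma$ of diameter at most $R$ with $T_p(\gamma)\le-\delta_*\sigma(R)$.
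\end{proposition}

A lower bound on the variance does not give this directly, because $h-g$ can be as large as the fluctuations. We need two lemmas.

\begin{lemma}\label{lem:soft}
For $r\ge1$ and $z\in\RR^d$ there is $X\ge0$ with $\|X\|\le C$ such that, whenever $|y-x|\le4r$,
\begin{equation}\label{eq:soft}
T_p(x,y)\ge\tfrac13\sigma(r)\big(2N_r(y-x)-\min\{N_r(x-z),N_r(y-z)\}-X\big).
\end{equation}
Consequently, if a path $\gamma$ of diameter at most $4r$ has an endpoint $x$, then each of its vertices $u$ satisfies
\begin{equation}\label{eq:confine}
N_r(u-z)\le3N_r(x-z)+2X+3T_p(\gamma)/\sigma(r).
\end{equation}
\end{lemma}

\begin{proof}
Use a $1$-net. For $x\in\cell(a)$ and $y\in\cell(b)$, \eqref{eq:sandwich}, \eqref{eq:sharp} and \eqref{eq:N} give $T_p(x,y)\ge\sigma(r)(N_r(b-a)-V_{ab})$ with $\|V_{ab}\|\le C$. Apply \eqref{eq:weighted} to $3V_{ab}$, with the weights $N_r(b-a)+\min\{N_r(a-z),N_r(b-z)\}$. This proves \eqref{eq:soft}.

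For \eqref{eq:confine}, cut $\gamma$ at $u$ and apply \eqref{eq:soft} to both pieces. This gives
\[
3T_p(\gamma)/\sigma(r)\ge2N_r(u-x)-N_r(x-z)-N_r(u-z)-2X,
\]
and the triangle inequality for $N_r$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:slow}
There are $c_1,r_1>0$, and for each $A\ge1$ a number $c(A)>0$, such that for $r\ge r_1$ and $z\in\RR^d$ the increasing event
\[
\big\{T_p(x,y)\ge c_1\sigma(r)\text{ whenever }x\in z+AQ_r\text{ and }r/2\le|y-x|\le2r\big\}
\]
has probability at least $c(A)$.
\end{lemma}

\begin{proof}
By \eqref{eq:soft}, with probability at least $1/2$ we have $T_p(x,y)\ge\sigma(r)$ for all such pairs with $N_r(y-x)\ge A+C$. The remaining pairs are covered by $C(A,\eps)$ pairs of $\eps$-cells $\cell(a),\cell(b)$. If $\eps\le1/8$, these have $|b^+-a^-|\ge r/4$.

Since $h\ge p-C$, \eqref{A3} gives $c_1\in(0,1)$ such that $T_p(a^-,b^+)\ge2c_1\sigma(r)$ with probability at least $\eps_0$, for large $r$. By \eqref{eq:sharp} we can fix $\eps$ and $r_1$ so that $\Prob(U(a)+U(b)>c_1\sigma(r))\le\eps_0/2$. By \eqref{eq:sandwich}, $T_p\ge c_1\sigma(r)$ on $\cell(a)\times\cell(b)$ with probability at least $\eps_0/2$. All these lower bounds on $T_p$ are increasing events, so Harris' inequality completes the proof.
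\end{proof}

\subsection{Proof of Proposition~\ref{prop:fast}}

Suppose that fast paths are rare. We will show that crossings of almost zero reduced time are then common on a smaller scale. An exploration argument will then contradict Lemma~\ref{lem:slow}.

Let $W\ge0$ be the maximum of $-T_p(\gamma)$ over paths of diameter at most $R$ that have an endpoint in $A_0Q_R$. We will choose $A_0$ and an integer $M\ge4$ such that, for all large $R$,
\begin{equation}\label{eq:W}
\Prob\big(W>\sigma(R)/M\big)\ge1/M .
\end{equation}
By \eqref{eq:confine} with $z=0$, this gives the proposition with $\delta_*=1/(2M)$ and $A_*=3A_0+C\log M$.

Suppose \eqref{eq:W} fails, and put $r=R/M$. The constants below do not depend on $M$ or $A_0$. The scale $R$ is large depending on $M$.

\medskip
\emph{Step 1: cheap crossings.}
Let $p$ support $g$ at the unit vector $\theta$. Let $\gamma$ consist of the first $M$ of the $r$-steps $\gamma_i$ of $\Gamma(0,2R\theta)$, and let $u$ be its endpoint. Then $T_p(\gamma)=T_p(0,2R\theta)-T_p(u,2R\theta)$. Use \eqref{eq:sharp}, then \eqref{eq:soft} with $z=2R\theta$, and then \eqref{eq:confine} with $z=0$, all at scale $R$. They give $A_1$ such that, with probability at least $3/4$,
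\[
T_p(\gamma)\le A_1\sigma(R)\qquad\text{and}\qquad\gamma\subset A_1Q_R .
\]
We require $A_0\ge A_1$. If also $W\le\sigma(R)/M$, then $T_p(\gamma_i)\ge-\sigma(R)/M$ for each $i$. So, with probability at least $1/2$,
\begin{equation}\label{eq:s}
\sum_{i\le M}T_p(\gamma_i)_+\le Ms,\qquad s:=\frac{(A_1+1)\sigma(R)}M\le CM^{\beta-1}\sigma(r).
\end{equation}

Apply Lemma~\ref{lem:BK} with $\phi(t)=t_+$ and a $\frac1{20}$-net at scale $r$. We get $Z\ge1/24$, so some net point $a$ satisfies
\[
\sum_b\E e^{-(Y_{ab})_+/s}\ge1/25 .
\]
For large $M$ we have $s\le\sigma(r)$. Then \eqref{eq:soft} with $z=a$ bounds the term indexed by $b$ by $Ce^{-cN_r(b-a)}$. Hence there is $b$ with $N_r(b-a)\le A_2$ whose term is at least $4c_2$, for some constants $A_2,c_2>0$. With $C_2=\log(1/(2c_2))$, this implies
\begin{equation}\label{eq:cheap}
\Prob(Y_{ab}\le C_2s)\ge2c_2 .
\end{equation}

Some $r$-step joins the two cells. After translating both by a lattice vector, we may assume $0\in\cell(a)$. Each cell has diameter at most $r/20$, so $r/2\le|y-x|\le2r$ on $\cell(a)\times\cell(b)$. Fix $A_0=\max\{A_1,A_2+1\}$. Both cells then lie in $A_0Q_R$.

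Let $V$ be the set of lattice points of norm at most $2r$. A \emph{crossing} is a path in $V$ from $\cell(a)$ to $\cell(b)$. Let $\mathcal G$ be the event that some crossing has reduced time at most $(C_2+2)s$ on each of its subpaths. If $W\le\sigma(R)/M$, then every initial or final segment of a crossing has reduced time at least $-s$. So \eqref{eq:cheap} gives
\[
\Prob(\mathcal G)\ge2c_2-1/M\ge c_2
\]
for large $M$.

\medskip
\emph{Step 2: exploration.}
The \emph{height} of a path is the largest reduced time of an initial segment. Let $Y$ be the least height of a crossing. By Lemma~\ref{lem:slow}, $\Prob(Y\ge c_1\sigma(r))\ge c_3$ for a constant $c_3>0$. Let $\mathcal H$ be the event that some single oriented edge in $V$ has reduced time greater than $s$. Then $\Prob(\mathcal H)\le Cr^de^{-cs}\le c_2c_3/2$ for large $R$.

Fix $t\in[0,c_1\sigma(r))$. Let $E_t$ be the set of vertices reachable from $\cell(a)$ by a path in $V$ of height at most $t$. Thus $Y>t$ exactly when $E_t$ misses $\cell(b)$. For each set $F$, the event $\{E_t=F\}$ depends only on edges with an endpoint in $F$. Indeed, a path from $\cell(a)\cap\ZZ^d\subset F$ uses only such edges up to its first vertex outside $F$.

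Take independent configurations $\omega,\omega'$. Let $\tilde\omega$ agree with $\omega$ on edges with an endpoint in $E_t(\omega)$, and with $\omega'$ elsewhere. Then $\tilde\omega$ has the original law, and $E_t(\tilde\omega)=E_t(\omega)$.

Suppose $Y(\omega)>t$ and $\omega'\in\mathcal G$. Let $\gamma'$ witness $\mathcal G$, and let $u$ be its last vertex in $E_t$. Follow a path of height at most $t$ to $u$, and then follow $\gamma'$. After the first edge beyond $u$, this crossing has the weights of $\omega'$. So, unless $\tilde\omega\in\mathcal H$, we have $t<Y(\tilde\omega)\le t+(C_2+3)s$. Therefore
\[
\Prob\big(t<Y\le t+(C_2+3)s\big)\ge c_2c_3/2\qquad\text{for all }0\le t<c_1\sigma(r).
\]
By \eqref{eq:s}, there are at least $cM^{1-\beta}$ disjoint intervals of this form. For large $M$ this is impossible. This proves \eqref{eq:W}, and with it the proposition.\qed

\section{Regularity of the limit shape}\label{sec:shape}

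Theorem~\ref{thm:shape} is a deterministic consequence of the following inequality. We first derive the theorem and then prove the inequality.

\begin{proposition}\label{prop:quasi}
There is $K_0$ such that, for all $p,p'\in\PP$ and all unit vectors $x,y$ with $G_p(x)=0$,
\begin{equation}\label{eq:quasi}
G_{p'}(y)\le K_0\big(G_{p'}(x)+G_p(y)\big).
\end{equation}
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:shape}}

Let $\theta,u$ be orthogonal unit vectors. Put $F(s)=g(\theta+su)$, and let $\mu$ be the measure $F''$. Fix $L\ge1$, independent of $\theta$ and $u$, with $F(\pm L)\ge F(0)+1$. Then $\mu(I_0)\asymp1$, where $I_0=(-2L,2L)$. Each one-sided derivative of $F$ at $s$ equals $p(u)$ for some $p$ supporting $g$ at $\theta+su$.

Take $s_0<s_1<s_2$ in the closure of $I_0$. Let $p'$ correspond to the left derivative at $s_0$, and $p$ to the right derivative at $s_1$. Apply \eqref{eq:quasi} with $x$ and $y$ proportional to $\theta+s_1u$ and $\theta+s_2u$. For a constant $K_1$ we obtain
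\[
(s_2-s_1)\mu[s_0,s_1]\le K_1\big((s_1-s_0)\mu[s_0,s_1]+(s_2-s_1)\mu(s_1,s_2)\big).
\]
So $\mu[s_0,s_1]\le2K_1\mu(s_1,s_2)$ whenever $s_1-s_0\le(s_2-s_1)/(2K_1)$. The reflected statement also holds. Thus lengthening an open interval at one end, by at most a fraction $1/(2K_1)$ of its length, multiplies its mass by at most $1+2K_1$. Iteration gives the first inequality in
\begin{equation}\label{eq:doubling}
c\Big(\frac{|I'|}{|I|}\Big)^{a_2}\mu(I)\le\mu(I')\le C\Big(\frac{|I'|}{|I|}\Big)^{a_1}\mu(I),
\end{equation}
for all intervals $I'\subset I\subset I_0$ and some $a_2\ge a_1>0$.

For the second inequality, note that by the first, each open third of $I$ carries a fixed fraction of $\mu(I)$. A subinterval of length $|I|/3$ misses one of these thirds, so its mass is at most $(1-c)\mu(I)$. Now iterate.

In particular $\mu$ has no atoms in $I_0$. As $u$ is arbitrary, exactly one functional $p_\theta$ supports $g$ at $\theta$. So the convex function $g$ is $C^1$ away from $0$. Moreover, \eqref{eq:doubling} gives, for $s,t\in[-1,1]$,
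\begin{equation}\label{eq:breg}
F(t)-F(s)-F'(s)(t-s)\asymp|t-s|\,\mu[s\wedge t,s\vee t].
\end{equation}
For unit vectors $x,\theta$ at angle at most $\pi/4$, this proves the power bounds of the theorem, with $\gamma_i=1+a_i$. It also proves
\begin{equation}\label{eq:sym}
G_{p_x}(\theta)\asymp G_{p_\theta}(x).
\end{equation}
The zero set of $G_{p_\theta}$ is a convex cone that does not contain $-\theta$. By the lower power bound, it is the ray through $\theta$. So $\mathcal B$ is strictly convex, and compactness extends the power bounds and \eqref{eq:sym} to all pairs of unit vectors.

Finally, let $p=p_\theta$ and $q=p_x$, with $x,y$ unit vectors. By \eqref{eq:quasi},
\[
G_p(y)\le K_0(G_p(x)+G_q(y)),\qquad G_q(y)\le K_0(G_q(\theta)+G_p(y)).
\]
Together with \eqref{eq:sym} and homogeneity, this is \eqref{R}.\qed

\subsection{Proof of Proposition~\ref{prop:quasi}}

Put $\psi=p-p'=G_{p'}-G_p$. We will find $B$ and $R_1$ such that
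\begin{equation}\label{eq:goal}
R\ge R_1,\quad G_{p'}(Rx)\le\sigma(R)\quad\Longrightarrow\quad\psi\le B^2\sigma(R)\ \text{ on }S_R^p .
\end{equation}
This suffices. Indeed, every small $\lambda>0$ equals $\sigma(R)/R$ for some $R\ge R_1$. If such a $\lambda$ exceeds $G_{p'}(x)+G_p(y)$, then \eqref{eq:goal} gives $G_{p'}(y)\le(1+B^2)\lambda$. When $G_{p'}(x)+G_p(y)$ is not small, \eqref{eq:quasi} follows from $G_{p'}(y)\le C$.

Assume the hypothesis of \eqref{eq:goal}, and write $\sigma=\sigma(R)$.

\medskip
\emph{Step 1: a fast path inside a slab.}
For $\eta\in(0,1/2]$ put $q_0=(1-\eta)p+\eta p'$. Then $q_0\le g$ and $g(x)-q_0(x)\le\eta\sigma/R$. Hence $q:=q_0/\max_{\mathcal B}q_0$ belongs to $\PP$, and $|q-q_0|\le C\eta\sigma/R$. On $S_R^q$ we therefore have
\[
(1-\eta)G_p+\eta G_{p'}=g-q_0\le C\sigma .
\]
It follows that the set $\Omega:=A_*Q_R^q$ satisfies
\begin{equation}\label{eq:Omega}
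\Omega\subset CQ_R^p,\qquad\Omega\subset(C/\eta)Q_R^{p'},\qquad|\psi|\le C_1\sigma/\eta\ \text{ on }\Omega .
\end{equation}

Cover $\Omega$ by $C\eta^{-d}$ translates of $Q_R^{p'}$, and apply \eqref{eq:soft} for $p'$ at their centers. With probability at least $1-\delta_*/2$, every path in $\Omega$ of diameter at most $R$ has $T_{p'}(\gamma)\ge-C\sigma\log(1/\eta)$. On this event, a path given by Proposition~\ref{prop:fast} for $q$ satisfies
\[
(1-\eta)T_p(\gamma)\le T_q(\gamma)+C\eta\sigma-\eta T_{p'}(\gamma)\le\big(-\delta_*+C\eta\log(1/\eta)\big)\sigma .
\]
Fix $\eta$ small. Then, with probability at least $\delta_*/2$, the set $\Omega$ contains a path with $T_p(\gamma)\le-\delta_*\sigma/2$. Call any path with this bound \emph{fast}.

\medskip
\emph{Step 2: independent translates.}
Let $\eps>0$ be small. By \eqref{eq:Omega}, $\Omega$ is covered by $C\eps^{-d}$ balls of $N_R^p$-radius $\kappa\eps/2$ centered in $\Omega$. So there are centers $a,b$ such that, with probability at least $c\eps^{2d}$, a fast path in $\Omega$ leads from the ball around $a$ to the ball around $b$. Choose $m=m(\eps)$ with $(1-c\eps^{2d})^m\le\eps$.

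Suppose $\psi(w)>B^2\sigma$ for some $w\in S_R^p$. Put $z_i=\lfloor iw/B\rfloor$ for $1\le i\le m$. If $B$ and $R_1$ are large depending on $\eps$, then for $i\ne j$,
\[
N_R^p(z_i)\le\frac mB+\frac C\sigma\le\frac{\kappa\eps}2,\qquad|\psi(z_i-z_j)|\ge B\sigma-C>\frac{2C_1\sigma}\eta .
\]
By the second bound and \eqref{eq:Omega}, the sets $\Omega+z_i$ are disjoint, so the translated events are independent. By the first bound, each translated event provides a fast path from the $\eps$-cell of $a$ to the $\eps$-cell of $b$, where cells are taken for $p$ at scale $R$. Such a path therefore exists with probability at least $1-\eps$.

Put $\xi=T_p(a^-,b^+)$. By \eqref{eq:sandwich}, \eqref{eq:sharp} and Markov's inequality, $\xi\le-\delta_*\sigma/4$ outside an event of probability at most $C\eps^\alpha$, provided $R_1$ is large. On the other hand, $\E\xi\ge-C$ and $\Var\xi\le C\sigma^2$. The Cauchy--Schwarz inequality now gives
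\[
0=\E(\xi-\E\xi)\le-(1-C\eps^\alpha)\,\delta_*\sigma/5+C\eps^{\alpha/2}\sigma .
\]
This is false for a small constant $\eps$. Hence \eqref{eq:goal} holds.\qed

\section{Lower bound on the variance of transverse increments}

By Theorem~\ref{thm:shape}, the results of Section~\ref{sec:upper} now apply in all directions with the same constants. Use the notation of Theorem~\ref{thm:main}. We first note that
\begin{equation}\label{eq:Dtight}
\|D-\bar D\|\le C\sigma(k).
\end{equation}
If $k=n$, this follows from \eqref{eq:sharp}. Otherwise $0,v\in\mathcal I(k)$ and $0\le\bar D\le\sigma(k)$, so it follows from Theorem~\ref{thm:upper}. The lower bound comes from the next proposition.

\begin{proposition}\label{prop:tail}
For every $A>0$ there are $c(A),L(A)>0$ such that, if $L(A)\le|v|\le n$, then
\[
\Prob\big(D\ge\bar D+A\sigma(k)\big)\ge c(A).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
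Both upper bounds follow from \eqref{eq:Dtight}. It also gives $C_1$ with $\Prob(D\le\bar D+C_1\sigma(k))\ge1/2$. Apply Proposition~\ref{prop:tail} with $A=C_1+1$. If $D'$ is an independent copy of $D$, then
\[
\Var D=\tfrac12\E(D-D')^2\ge\tfrac12c(A)\sigma(k)^2.\qedhere
\]
\end{proof}

To prove the proposition, we make a small neighborhood of $n\theta+v$ expensive to enter. We then show that $n\theta$ can be reached efficiently without using that neighborhood.

\subsection{An expensive neighborhood}

\begin{lemma}\label{lem:thin}
For every $B>0$ there is $\eps\in(0,1)$ such that $\sigma(\ell)N_\ell\ge B\sigma(r)N_r$ for all $p\in\PP$ and $1\le\ell\le\eps r$.
\end{lemma}

\begin{proof}
Let $p=p_\theta$. Take $y\in(\sigma(r)/\sigma(\ell))S_\ell$. Then $G(y)\le\sigma(r)$ and $|y|\le\rho r$, where $\rho=C\eps^{1-\beta}<1$. Write $y=t\theta+w$ with $w$ orthogonal to $\theta$. Since $t\le\rho r$, we have $G(\rho r\theta+w)\le G(y)\le\sigma(r)$.

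By \eqref{eq:doubling} and \eqref{eq:breg}, $G(\theta+\lambda u)\le C\lambda^{1+a_1}G(\theta+u)$ for $u$ orthogonal to $\theta$, $|u|\le1$ and $0\le\lambda\le1$. Taking $u=w/(\rho r)$ and $\lambda=\sqrt\rho$ gives
\[
G(\sqrt\rho\,r\theta+w)\le C\rho^{a_1/2}\sigma(r).
\]
Apply \eqref{eq:N} to $\sqrt\rho\,r\theta+w$ and to $(\sqrt\rho\,r-t)\theta$. We get $N_r(y)\le C\rho^{a_1/2}+4\sqrt\rho$, which is at most $1/(2B)$ for small $\eps$. Thus $(\sigma(r)/\sigma(\ell))Q_\ell\subset B^{-1}Q_r$, as required.
\end{proof}

\begin{lemma}\label{lem:trap}
Let $q\in\PP$, $b\in\RR^d$ and $V=(b+Q_r^q)\cap\ZZ^d$. Let $\partial V$ be the set of vertices of $V$ with a neighbor outside $V$. For $A>0$, let $\mathcal A$ be the event that every path in $V$ from $\partial V$ to $\lfloor b\rfloor$ has $T_q(\gamma)\ge A\sigma(r)$. Then $\Prob(\mathcal A)\ge c(A)>0$ for $r\ge r(A)$.
\end{lemma}

\begin{proof}
All norms are taken for $q$. Put $b_0=\lfloor b\rfloor$. For large $r$, \eqref{eq:N} shows that $b_0\in V$ and that $N_r(b_0-z)\ge1/2$ for $z\in\partial V$. By \eqref{eq:soft} there is $C_1$ such that, for any $1\le\ell\le r$, the increasing event
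\[
\mathcal A_1=\big\{T_q(z,b_0)\ge\tfrac23\sigma(\ell)N_\ell(b_0-z)-C_1\sigma(r)\text{ for all }|z-b_0|\le\ell\big\}
\]
has probability at least $1/2$. Take $\ell=\eps r$, with $\eps$ from Lemma~\ref{lem:thin} for $B=3(A+C_1)$. On $\mathcal A_1$, the required bound holds for all paths from $\partial V$ that start within distance $\ell$ of $b_0$.

Let $m\ge4$ and $\ell'=\ell/m$. By \eqref{eq:Q}, $V\subset b+C(m/\eps)Q_{\ell'}$. Let $\mathcal A_2$ be the event of Lemma~\ref{lem:slow} for this set at scale $\ell'$. A path in $V$ that starts farther than $\ell$ from $b_0$ and ends at $b_0$ splits into at least $m/2$ $\ell'$-steps and a remainder. On $\mathcal A_1\cap\mathcal A_2$, its reduced time is at least
\[
\tfrac m2c_1\sigma(\ell')-C_1\sigma(r)\ge\big(c\,\eps^\beta m^{1-\beta}-C_1\big)\sigma(r).
\]
This exceeds $A\sigma(r)$ for a suitable $m=m(A)$. Harris' inequality gives $\Prob(\mathcal A_1\cap\mathcal A_2)\ge c(A)$.
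\end{proof}

\subsection{Proof of Proposition~\ref{prop:tail}}

Put $a=n\theta$ and $b=a+v$, and let $q$ support $g$ at $b$. We have $|b|\asymp n$. By \eqref{eq:vk} and $|v|\le n$ we have $k\ge c|v|$, so we may assume that $k$ is large.

For a small constant $\eps$, put $r=\eps k$ and $V=(b+Q_r^q)\cap\ZZ^d$. Then $0\notin V$. Fix $C_0\ge1$, independent of $\eps$, such that $r':=C_0r$ satisfies
\begin{equation}\label{eq:rprime}
r'g(\theta)\ge r+\sup_{Q_r^q}|q| .
\end{equation}
Put $a'=a-r'\theta$. There is $C_1$, independent of $\eps$, such that for small $\eps$ and large $k$ the following hold together with probability at least $1/2$:
\begin{enumerate}
\item[(a)] $T(0,b)\ge T(0,a)+\bar D-C_1\sigma(k)$;
\item[(b)] $T(0,z)+q(b-z)\ge T(0,b)-C_1\sigma(k)$ for all $z\in V$;
\item[(c)] $T(0,a')\le T(0,a)-r'g(\theta)+C_1\sigma(k)$;
\item[(d)] $T(a',a)\le r'g(\theta)+C_1\sigma(k)$, and $\Gamma(a',a)\subset a+C_1Q_r^p$.
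\end{enumerate}
Here (a) comes from \eqref{eq:Dtight}. Items (b) and (c) come from Proposition~\ref{prop:osc}, at $b$ and at $a$ respectively. For (d), \eqref{eq:sharp} gives $\|T_p(a',a)\|\le C\sigma(r)$. By the shape theorem, $\Gamma(a',a)$ has diameter at most $Cr$ with probability tending to $1$. The inclusion then follows from \eqref{eq:confine} and \eqref{eq:Q}.

\medskip
\emph{On this event, $\Gamma(0,a')$ avoids $V$.}
By (a)--(c), \eqref{eq:rprime} and $\bar D\ge0$, every $z\in V$ satisfies
\[
T(0,z)\ge T(0,a')+r-3C_1\sigma(k)>T(0,a')
\]
when $k$ is large.

\medskip
\emph{On this event, $\Gamma(a',a)$ avoids $V$.}
Put $x=k\theta+v$ and $\Phi=G_p(x)$. Since $1<k\le k_\theta(v)$, we have $\Phi\ge\sigma(k)$. Since $k\le n$, we have $G_p(b)\le\Phi$. Let $q'$ support $g$ at $x$, and put $\psi=q'-p$. Then
\[
\psi(v)=\psi(x)-k\psi(\theta)=\Phi+kG_{q'}(\theta)\ge\Phi .
\]
As $|x|\ge ck$, \eqref{R} at $x$ gives $|\psi(y)|\le C(G_p(y)+|y|\Phi/k)$ for all $y$. For $y\in S_r^q$, \eqref{R} at $b$ gives
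\[
G_p(y)\le C(\sigma(r)+r\Phi/n)\le C\eps^\alpha\Phi .
\]
The same bound holds on $S_r^p$ by definition. Hence $|\psi|\le C\eps^\alpha\Phi$ on $Q_r^p\cup Q_r^q$. Fix $\eps$ so small that this forces $v\notin C_1Q_r^p+Q_r^q$. Then $V$ is disjoint from $a+C_1Q_r^p$, and (d) gives the claim.

\medskip
\emph{Conclusion.}
Let $T^\circ$ be the passage time over paths that use no edge with both endpoints in $V$. Put
\[
\xi:=\min_{z\in V}\big[T(0,z)+q(b-z)\big]-T^\circ(0,a).
\]
When (a)--(d) hold, the two claims give
\[
T^\circ(0,a)\le T(0,a')+T(a',a)\le T(0,a)+2C_1\sigma(k).
\]
So the event $\mathcal E=\{\xi\ge\bar D-4C_1\sigma(k)\}$ has probability at least $1/2$.

Let $\mathcal A$ be the event of Lemma~\ref{lem:trap}, with a parameter $A'$ in place of $A$. It is increasing and depends only on the weights inside $V$. For fixed weights outside $V$, the event $\mathcal E$ is also increasing in the weights inside $V$. Harris' inequality, applied conditionally on the outside weights, gives $\Prob(\mathcal A\cap\mathcal E)\ge c(A')/2$.

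Let $z$ be the vertex of $\Gamma(0,b)$ that follows its last vertex outside $V$. Then $z\in\partial V$, and on $\mathcal A$ we have
\[
T(0,b)\ge T(0,z)+q(b-z)+A'\sigma(r)-C.
\]
Since $T(0,a)\le T^\circ(0,a)$, on $\mathcal A\cap\mathcal E$ we obtain
\[
D\ge\xi+A'\sigma(r)-C\ge\bar D+(c\,\eps^\beta A'-4C_1)\sigma(k)-C .
\]
Choosing $A'$ large depending on $A$ completes the proof.\qed

\end{document}
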